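\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\pl}{pl}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Hair}{Hair}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Branched cyclic covers and the separation of knots]
{Branched cyclic covers and the separation of arborescent knots by finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

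\begin{abstract}
We prove that rational Vassiliev invariants separate arborescent knots up to finite ambiguity. The same holds for all knots whose double branched cover is a graph manifold. The Alexander polynomial and the three-loop part of the Kontsevich integral suffice, and so do the coloured HOMFLY polynomials.

The first part shows that the coloured HOMFLY polynomials of a knot determine the planar part of the LMO invariant of its branched cyclic covers, in every degree above one. The second part writes the degree two LMO invariant of a plumbed manifold, up to an additive constant, as a sum of squares with positive coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an oriented knot $K\subset S^3$ and an integer $p\geq2$, let $\Sigma^p_K$ be the $p$-fold cyclic cover of $S^3$ branched over $K$. Let $\cG$ be the set of knots for which $\Sigma^2_K$ is a graph manifold, connected sums being allowed. This set contains every \emph{arborescent} knot, that is, every knot which bounds a plumbing of twisted bands along a tree \cite{BS}. It also contains the torus knots, and it is closed under connected sum. Write $\Delta_K$ for the Alexander polynomial, $Z(K)$ for the Kontsevich integral, and $Z^{(b)}(K)$ for the part of $\log Z(K)$ made of diagrams with $b$ loops.

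Our subject is the conjecture that Vassiliev invariants separate knots (see \cite[Chapters 2 and 3]{Oht}). Over $\Q$ it says that $Z$ is injective. We prove that $Z$ is finite-to-one on $\cG$.

\begin{theorem}[Main theorem]\label{main}
Let $K$ be any knot.
\begin{enumerate}
\item Only finitely many $K'\in\cG$ satisfy $\Delta_{K'}=\Delta_K$ and $Z^{(3)}(K')=Z^{(3)}(K)$.
\item Only finitely many $K'\in\cG$ have the same coloured HOMFLY polynomials as $K$.
\end{enumerate}
If $K$ is the unknot, then in both cases $K'$ must be the unknot.
\end{theorem}

Since $Z(K)$ determines $\Delta_K$, only finitely many arborescent knots can share all their rational Vassiliev invariants. Here the coloured HOMFLY polynomials are the quantum $\fsl_N$ invariants, for all $N$ and all irreducible finite-dimensional representations.

The theorem falls short of the full conjecture in two ways. It says nothing about the number of knots outside $\cG$ with given invariants. It also leaves a finite ambiguity inside $\cG$, which our method cannot remove, because $\Sigma^2_K$ is unchanged by mutation and by reversal.

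The argument has two parts. The first, Theorem \ref{cover}, applies to all knots and all $p$. It recovers the planar part of the LMO invariant of $\Sigma^p_K$ from quantum invariants of $K$. The second, Theorem \ref{proper}, shows that the order of the first homology and the degree two LMO invariant determine a graph manifold of odd order up to finitely many choices.

Kricker \cite{K1} proved that a rational invariant which factors non-trivially through the LMO invariant on homology spheres is never of finite type when composed with $\Sigma^p$. An invariant of this sort is what Theorem \ref{main} requires. Indeed, for every $n$ there are infinitely many two-bridge knots whose Vassiliev invariants of order at most $n$ are trivial \cite{St1}.

The closest earlier work is the following. Mullins \cite{Mul} expressed the Casson--Walker invariant of $\Sigma^2_K$ through the Jones polynomial and the signature, and Garoufalidis \cite{Gar} treated the LMO invariant of covers of twisted doubles. Garoufalidis and Kricker \cite{GK2} computed the LMO invariant of $\Sigma^p_K$ from the signature and the rational lift $Z^{\rm rat}(K)$. Their formula is the basis of Part 1. It does not immediately give a statement about Vassiliev invariants, because $Z^{\rm rat}$ includes a matrix which determines the Blanchfield form, and because the map carrying $Z^{\rm rat}$ to $Z$ is not injective \cite{PM}. Bar-Natan and Lawrence \cite{BL} computed the LMO invariant of Seifert spaces and showed that it separates Seifert integral homology spheres. Part 2 uses their calculus, whose Lie-theoretic counterpart is the matrix model of \cite{Mar}. Massuyeau and Moussard \cite{MM} gave a splicing formula and raised the separation problem for graph manifolds.

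Lower bounds for the complexity of a knot in terms of its quantum invariants have usually come from a condition on diagrams, such as adequacy or semiadequacy, which prevents cancellation \cite{LT,St2}. This covers Montesinos knots but, as far as we know, not arborescent knots in general. Some restriction on the knots or the invariants is needed, since infinitely many knots can share one HOMFLY polynomial \cite{Kan}. In our argument cancellation is prevented by a positivity property of the branched cover.

The published results that we use are stated in an appendix.

\section{Part 1: Quantum invariants of a knot and its branched cyclic covers}

For a rational homology sphere $M$, let $z_d(M)$ be the degree $d$ part of the logarithm of its LMO invariant, normalised as in Section \ref{diagrams}. It is a combination of connected trivalent graphs with $2d$ vertices.

\begin{definition}
Let $\Gamma$ be a connected trivalent graph with $2d$ vertices. Its $\gl_N$ weight is a polynomial in $N$ of degree at most $d+2$. The \emph{planar part} $\pl(\Gamma)$ is the coefficient of $N^{d+2}$.
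\end{definition}

The number $\pl(\Gamma)$ is a signed count of embeddings of $\Gamma$ in the sphere \cite{BN2}. In degree two the connected graphs span a line, generated by the graph $\theta_2$ obtained by gluing together two wheels with two legs. Its $\gl_N$ weight is $4N^2(N^2-1)$, so $\pl(\theta_2)=4$.

\begin{definition}
The rational number $\lambda(M)$ is defined by
\[
z_2(M)=\frac{\lambda(M)}{2304}\,\theta_2 .
\]
\end{definition}

Thus $\lambda=576\pl(z_2)$, and $\lambda$ is additive under connected sum. It should not be confused with the Casson--Walker invariant, which lies in degree one.

\begin{theorem}[Main theorem of Part 1]\label{cover}
Let $K$ and $K'$ be knots, and suppose that $\Sigma^p_K$ is a rational homology sphere.
\begin{enumerate}
\item If $K$ and $K'$ have the same coloured HOMFLY polynomials, then $\Delta_K=\Delta_{K'}$, and
\[
\pl z_d(\Sigma^p_K)=\pl z_d(\Sigma^p_{K'})\qquad\text{for all } d\geq2 .
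\]
\item If $\Delta_K=\Delta_{K'}$ and $Z^{(3)}(K)=Z^{(3)}(K')$, then $\lambda(\Sigma^p_K)=\lambda(\Sigma^p_{K'})$.
\end{enumerate}
\end{theorem}

Recall that $|H_1(\Sigma^p_K)|=\prod_{\zeta^p=1}|\Delta_K(\zeta)|$, the product being zero when the homology is infinite. So in both cases $\Sigma^p_{K'}$ is also a rational homology sphere, with first homology of the same order.

The proof uses the covering formula of Garoufalidis and Kricker (Theorem \ref{GKcover}). It associates to $K$ and $p$ a combination $\tilde s_d$ of connected trivalent graphs with $2d$ vertices. The edges carry \emph{beads} in $\Q[t^{\pm1},\Delta_K^{-1}]$, and
\begin{equation}\label{zd}
z_d(\Sigma^p_K)=\Lift_p(\tilde s_d)\qquad (d\geq2).
\end{equation}
In Section \ref{evaluate} we evaluate a graph with beads at a matrix $g\in GL_N(\mathbb C)$, by letting $t$ act on $\gl_N$ as $\Ad g$. The result is a rational function $w_N(\,\cdot\,;g)$ of $g$. Two lemmas then complete the calculation.

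\begin{lemma}\label{determined}
The coloured HOMFLY polynomials of $K$ determine $\Delta_K$ and, for all $p$, $N$ and $d$, the function $g\mapsto w_N(\tilde s_d;g)$. For $d=2$ this function is also determined by $p$, $N$, $\Delta_K$ and $Z^{(3)}(K)$.
\end{lemma}

For $N$ divisible by $p$, let $g_N$ be a diagonal matrix in which each $p$-th root of unity occurs $N/p$ times.

\begin{lemma}\label{limit}
Let $s$ be a combination of connected trivalent graphs with $2d$ vertices, whose beads have no poles at $p$-th roots of unity. Then
\[
\pl\big(\Lift_p s\big)=p\lim_{N\to\infty,\ p\mid N}N^{-d-2}\,w_N(s;g_N).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{cover}}

The polynomial $\Delta_K$ does not vanish at any $p$-th root of unity, so Lemma \ref{limit} applies to $\tilde s_d$. Together with \eqref{zd} it gives
\begin{equation}\label{planarformula}
\pl z_d(\Sigma^p_K)=p\lim_{N\to\infty,\ p\mid N}N^{-d-2}\,w_N(\tilde s_d;g_N)\qquad(d\geq2).
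\end{equation}
By Lemma \ref{determined}, the right side is determined by the coloured HOMFLY polynomials. When $d=2$ it is also determined by $\Delta_K$ and $Z^{(3)}(K)$. \qed

\begin{example}
Suppose $\Delta_K=1$. The $\gl_N$ weight of $Z^{(3)}(K)$ is a power series in $x\in\gl_N$. The proof of Lemma \ref{determined} shows that it has the form $R(e^x)$ for a rational function $R$ on $GL_N$, and that $w_N(\tilde s_2;g)=R(g)$. Hence
\[
\lambda(\Sigma^p_K)=576\,p\lim_{N\to\infty,\ p\mid N}N^{-4}R(g_N).
\]
The Taylor coefficients of $R$ at the identity are Vassiliev invariants. The invariant of the cover is read off from the value of $R$ at a matrix of order $p$.
\end{example}

\section{Proofs of the lemmas}

\subsection{Evaluating diagrams with beads}\label{evaluate}

Give $\gl_N$ the form $\tr(AB)$, and put
\[
\delta(g)=\det\big(\Delta_K(\Ad g):\gl_N\to\gl_N\big).
\]
Take $g\in GL_N(\mathbb C)$ with $\delta(g)\neq0$, and $y\in\gl_N$. Consider a uni-trivalent diagram with beads in $\Q[t^{\pm1},\Delta_K^{-1}]$. Place the tensor $\tr([A,B]C)$ at each trivalent vertex, the element $y$ at each leg, and the operator $f(\Ad g)$ along each oriented edge with bead $f$. Contract using the form, and call the result $w_N(\,\cdot\,;g,y)$. We omit $y$ when there are no legs and $g$ when there are no beads.

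The operator $\Ad g$ preserves the bracket and the form. So $w_N$ respects the holonomy and orientation reversal relations, as well as AS and IHX. It is multiplicative under disjoint union, rational in $g$ and polynomial in $y$. A leg attached to an edge acts there as $\ad y$. Therefore the bead $te^h$, in which $h$ marks a leg, acts as $\Ad(ge^y)$.

\subsection{Proof of Lemma \ref{determined}}

We use the notation of Section \ref{rational}. Put $R_d(g)=w_N(s_d;g)$. This rational function on $GL_N$ is regular at the identity, since $\Delta_K(1)=1$. By Theorem \ref{GKrat},
\begin{equation}\label{taylor}
R_d(e^x)=w_N\big(Z^{(d+1)}(K);x\big)
\end{equation}
as power series in $x$. A rational function on $GL_N$ is determined by its Taylor series at a regular point. So the right side of \eqref{taylor} determines $R_d$.

Next we check that the coloured HOMFLY polynomials determine these series. By the theorem of Kassel and Le--Murakami \cite{Kas,LM}, the quantum invariant of $K$ coloured by a representation $V$ of $\fsl_N$ is the value of the weight system $(\fsl_N,V)$ on the Kontsevich integral. Finite-dimensional irreducible representations separate the centre of $U(\fsl_N)$. So, by the PBW isomorphism, the quantum invariants determine the $\fsl_N$ weight of each homogeneous part of $Z(K)$ as a polynomial on $\fsl_N$. The same then holds for $\log Z(K)$.

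The knot is zero-framed, so $\log Z(K)$ has no strut. Its $\gl_N$ weight is therefore the pull-back of its $\fsl_N$ weight under the projection $\gl_N\to\fsl_N$. A connected diagram of degree $n$ with $\ell$ legs has $n-\ell+1$ loops, and its weight is homogeneous of degree $\ell$ in $x$. Hence $w_N(Z^{(b)}(K);x)$ is determined for every $b$. For $b=1$ this gives $\Delta_K$, by Theorem \ref{GKrat}, and with it $\delta$. For $b\geq2$ it gives the functions $R_d$.

It remains to pass from $s_d$ to $\tilde s_d$. Apply $w_N$ to the definition \eqref{twist} of $\tilde s_d$, with an additional factor $u$ at every trivalent vertex. The substitution $t\mapsto te^h$ replaces $g$ by $ge^{uy}$.

Consider the contribution of the matrix $W$. The blocks of $W(\Ad g)$ commute with one another, and $\det W=\pm\Delta_K$. So the determinant of $W(\Ad g)$ is $\pm\delta(g)$, with a sign independent of $g$. The weight of the one-loop series $\tr\log\big(W(te^h)W(t)^{-1}\big)$ is therefore $\log\big(\delta(ge^{uy})/\delta(g)\big)$. In particular it depends on $W$ only through $\Delta_K$.

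Finally, gluing all $h$-legs to $\alpha_p$ becomes the operation of applying a constant coefficient differential operator $A(u;\partial_y)$ and setting $y=0$. This operator depends only on $p$ and $N$. We obtain
\begin{multline}\label{twisted}
\exp\Big(\sum_{d\geq1}u^{2d}\,w_N(\tilde s_d;g)\Big)\\
=A(u;\partial_y)\left[\Big(\frac{\delta(ge^{uy})}{\delta(g)}\Big)^{-1/2}
\exp\Big(\sum_{d\geq1}u^{2d}R_d(ge^{uy})\Big)\right]_{y=0}.
\end{multline}
The part of the bracket of degree $\ell$ in $y$ is divisible by $u^\ell$. So each coefficient of a power of $u$ on the right is a finite sum. It involves only $\delta$ and the $R_d$, which proves the first assertion.

For the second, recall that every connected component of a diagram in $\alpha_p$ has at least two legs, and at least as many trivalent vertices as legs. Hence
\[
A(u;\partial_y)=1+u^2A_2(\partial_y)+\cdots,
\]
where $A_2$ has order two. Each omitted term has some order $\ell\geq2$ and a factor $u^k$ with $k+\ell>4$, so it does not contribute to \eqref{twisted} in order $u^4$ or below. Comparing the coefficients of $u^2$ and $u^4$ gives $w_N(\tilde s_1;g)=R_1(g)$ and
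\[
w_N(\tilde s_2;g)=R_2(g)+A_2(\partial_y)\Big[\big(\delta(ge^{y})/\delta(g)\big)^{-1/2}\Big]_{y=0}.
\]
By \eqref{taylor}, the first term is determined by $Z^{(3)}(K)$. The second is determined by $\Delta_K$. \qed

\subsection{Proof of Lemma \ref{limit}}

Since $(\Ad g_N)^p=1$, both sides depend only on the beads modulo $t^p-1$. By linearity we may assume that $s$ is a single graph $\Gamma$ whose beads are powers of $t$. Their exponents define a class $\beta\in H^1(\Gamma;\Z)$.

We use the surface expansion of the $\gl_N$ weight system \cite{BN1}. Expand $\tr([A,B]C)=\tr(ABC)-\tr(BAC)$ at every vertex. Each term chooses a cyclic order at every vertex, and so thickens $\Gamma$ to an oriented surface $S$. Its sign $\varepsilon(S)$ is the parity of the number of reversed vertices. A bead $t^n$ inserts $g^n$ on one side of a band and $g^{-n}$ on the other. Therefore
\[
w_N(\Gamma;g)=\sum_S\varepsilon(S)\prod_{c\subset\partial S}\tr\big(g^{\beta(c)}\big),
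\]
where $c$ runs over the boundary circles of $S$.

Now $\tr(g_N^{\,n})$ equals $N$ if $p\mid n$, and vanishes otherwise. A surface $S$ of genus $\gamma$ has $d+2-2\gamma$ boundary circles, so only planar surfaces survive in the limit. The boundary circles of a planar surface generate its first homology. Thus a planar $S$ contributes $\varepsilon(S)$ if $\beta\equiv0\pmod p$, and nothing otherwise.

The limit is consequently $\pl(\Gamma)$ if $\beta\equiv0\pmod p$, and zero otherwise. This is $\pl(\Lift_p\Gamma)/p$. \qed

\section{Part 2: Double branched covers which are graph manifolds}

The first homology of $\Sigma^2_K$ has odd order $|\Delta_K(-1)|$. We say that a three-manifold has \emph{odd order} if its first homology is finite of odd order.

\begin{theorem}[Main theorem of Part 2]\label{proper}
For every $C$ there are only finitely many graph manifolds $M$ of odd order with
\[
|H_1(M)|\leq C\qquad\text{and}\qquad\lambda(M)\leq C .
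\]
If $M\neq S^3$ is a graph manifold with $H_1(M)=0$, then $\lambda(M)>2$.
\end{theorem}

Let $T$ be a tree whose vertices $v$ carry integer weights $b_v$. Let $B$ be the symmetric matrix with $B_{vv}=b_v$, with $B_{vw}=1$ for adjacent vertices, and with all other entries zero. Let $M(T)$ be the plumbed manifold. It is obtained by surgery on a tree of Hopf-linked unknots with linking matrix $B$. Assume that $D=|\det B|$ is not zero, so that $D=|H_1(M(T))|$. Put
\[
G=B^{-1},\qquad \chi_v=2-d_v,
\]
where $d_v$ is the valence of $v$. The matrix $DG$ has integer entries.

\begin{lemma}\label{plumbing}
We have $\lambda(M(T))=\Phi(T)-2$, where
\[
\Phi(T)=\sum_{v,w}\chi_v\chi_wG_{vw}^2-\sum_v\chi_vG_{vv}^2 .
\]
\end{lemma}

The terms of $\Phi$ have both signs. We will regroup them for trees in normal form.

Call $T$ \emph{normal} if every vertex of valence at most two has weight at most $-2$. A \emph{node} is a vertex of valence at least three, and a \emph{chain} is a component of the complement of the nodes. The matrix of a chain in a normal tree is negative definite. We call the absolute value $a$ of its determinant the \emph{determinant} of the chain. An induction on the length shows that $a$ exceeds the length and is at least the absolute value of each weight. So $a\geq2$, and only finitely many chains have a given determinant. The off-diagonal corner entries of the inverse matrix are $\pm1/a$, as is its single entry when the length is one.

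Suppose that $T$ has a node. Then a chain is either an \emph{arm}, which runs from a node to a leaf, or a \emph{bridge} between two nodes. We regard adjacent nodes as joined by an empty bridge of determinant one. For a node $v$ put
\[
m_v=d_v-2-\sum a^{-2},\qquad n_v=d_v-2-\sum a^{-4},
\]
where the sums run over the determinants $a$ of the arms at $v$. There are at most $d_v$ arms, and $d_v\geq3$. Therefore
\begin{equation}\label{bounds}
m_v\geq\frac{3d_v-8}{4}\geq\frac{d_v}{12},\qquad n_v\geq\frac{15d_v-32}{16}\geq\frac{13}{16}.
\end{equation}

\begin{lemma}\label{positive}
Let $T$ be a normal tree with $D\neq0$. If $T$ has no node, then $\Phi(T)=2/D^2$. Otherwise
\[
\Phi(T)=\sum_{v,w\ \mathrm{nodes}}m_vm_w\,G_{vw}^2+\sum_{v\ \mathrm{node}}n_v\,G_{vv}^2 ,
\]
and the restriction of $G$ to the nodes is invertible.
\end{lemma}

\begin{example}\label{brieskorn}
The Brieskorn homology sphere $\Sigma(a_1,a_2,a_3)$ has a single node, at which $|G_{vv}|=a_1a_2a_3$. Hence
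\[
\lambda=(a_1a_2a_3)^2\Big[\Big(1-\sum a_i^{-2}\Big)^2+1-\sum a_i^{-4}\Big]-2 .
\]
For the Poincar\'e sphere this is $1152$. For a lens space of order $D$ we get $\lambda=2/D^2-2$, in agreement with \cite{BL}.
\end{example}

\subsection{Proof of Lemma \ref{plumbing}}

We use Theorem \ref{BLthm}. The surgery link $L$ of $T$ is built from an unknot by repeatedly taking a connected sum with a Hopf link. Attaching a new vertex $w$ to an old vertex $v$ multiplies the wheeled invariant by $\Omega_v^{-1}\exp(v\frown w)$. After the framings are inserted,
\[
Z^{\rm wh}(L)=e^{c\theta}\,\langle\Omega,\Omega\rangle^{-1}
\exp\Big(\frac12\sum_{v,w}B_{vw}\,v\frown w\Big)\prod_v\Omega_v^{1-d_v}
\]
for some $c\in\Q$. The surgery formula then gives, for some $c'\in\Q$,
\[
\hat Z(M(T))=e^{c'\theta}\,\langle\Omega,\Omega\rangle^{-1}
\Big\langle\exp\Big(-\frac12\sum_{v,w}G_{vw}\,v\frown w\Big),\ \prod_v\Omega_v^{\chi_v}\Big\rangle .
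\]
The last factor is a sum over all ways of joining the legs of the wheels in pairs. A pair of legs coloured $v$ and $w$ has weight $-G_{vw}$. The logarithm of this factor is the sum of its connected terms.

A connected term with four vertices arises in one of two ways.
\begin{itemize}
\item Two wheels $\omega_2$, coloured $v$ and $w$, are joined to each other. There are two such gluings, and each gives $\theta_2$. The total is
\[
\frac12\cdot\frac{2}{48^2}\sum_{v,w}\chi_v\chi_wG_{vw}^2\,\theta_2 .
\]
\item The legs of one wheel $\omega_4$ are paired. Two pairings give $\theta_2$, and the third gives the tetrahedron, which equals $\theta_2/2$. The total is
\[
-\frac1{5760}\cdot\frac52\sum_v\chi_vG_{vv}^2\,\theta_2 .
\]
\end{itemize}
These add up to $\Phi(T)\,\theta_2/2304$. The degree two part of $\log\langle\Omega,\Omega\rangle$ is $2\theta_2/48^2=2\theta_2/2304$, and $e^{c'\theta}$ affects the logarithm only in degree one. \qed

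\subsection{Proof of Lemma \ref{positive}}

Write
\[
\Phi=\sum_{v\neq w}\chi_v\chi_wG_{vw}^2+\sum_v\chi_v(\chi_v-1)G_{vv}^2 .
\]
Vertices of valence two contribute nothing, and leaves contribute nothing to the second sum. If $T$ is a single vertex, then $\chi=2$ and $\Phi=2/D^2$. If $T$ is a longer chain, the entry of $G$ between its two leaves is $\pm1/D$, and again $\Phi=2/D^2$.

Now suppose that $T$ has a node. Consider an arm at a node $v$, with determinant $a$, matrix $B_0$ and leaf $\ell$. Let $w$ be a vertex not on this arm. The rows of the equation $BG=I$ indexed by the arm give
\[
B_0\,(G_{iw})_{i}=-G_{vw}\,e_1,
\]
where $i$ runs along the arm and $e_1$ is the basis vector at its vertex adjacent to $v$. Hence
\begin{equation}\label{arm}
G_{\ell w}=\pm\,G_{vw}/a .
\end{equation}
If $\ell'$ is the leaf of another arm, of determinant $a'$ and attached at the node $v'$, then two applications of \eqref{arm} give $G_{\ell\ell'}=\pm G_{vv'}/aa'$. The case $v'=v$ is allowed.

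Group each node with the leaves of its arms, and put $k_v=d_v-2=-\chi_v$. For distinct nodes $v$ and $w$, the terms with the first index in the group of $v$ and the second in the group of $w$ sum to
\[
\Big(-k_v+\sum a^{-2}\Big)\Big(-k_w+\sum a'^{-2}\Big)G_{vw}^2=m_vm_wG_{vw}^2 .
\]
The terms with both indices in the group of $v$ sum to
\[
\Big[k_v(k_v+1)-2k_v\sum a^{-2}+\Big(\sum a^{-2}\Big)^2-\sum a^{-4}\Big]G_{vv}^2=(m_v^2+n_v)\,G_{vv}^2 .
\]
This proves the formula.

Let $\mathcal N$ be the set of nodes and $\mathcal C$ its complement. The block $B_{\mathcal{CC}}$ is negative definite. So the restriction of $G$ to $\mathcal N$ is the inverse of the Schur complement
\begin{equation}\label{schur}
B'=B_{\mathcal{NN}}-B_{\mathcal{NC}}\,B_{\mathcal{CC}}^{-1}\,B_{\mathcal{CN}} .
\end{equation}
\qed

\subsection{Proof of Theorem \ref{proper}}

By Theorem \ref{normal}, a graph manifold of odd order is a connected sum of manifolds $M(T)$ with $T$ normal. We first treat a single tree.

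\emph{Step 1. For given $D$ and $F$, only finitely many normal trees have $|\det B|=D$ and $\Phi\leq F$.}

Finitely many such trees have no node, so assume that $T$ has one. By Lemma \ref{positive}, for each node $v$ there is a node $w$ with $G_{vw}\neq0$. Then $|G_{vw}|\geq1/D$. By \eqref{bounds}, the term $m_vm_wG_{vw}^2$ is at least $d_v/(48D^2)$. All terms in the formula of Lemma \ref{positive} are non-negative, so
\[
\sum_{v\in\mathcal N}d_v\leq48D^2F .
\]
This bounds the number of nodes and the number of chains.

Since $m_v\geq1/4$, we also have $G_{vw}^2\leq16F$ for all nodes $v$ and $w$. These entries lie in $\frac1D\Z$. So there are finitely many possibilities for the restriction of $G$ to the nodes, and hence for its inverse $B'$.

If two nodes $v$ and $w$ are joined by a bridge of determinant $e$, then \eqref{schur} gives $B'_{vw}=\pm1/e$. So the determinants of the bridges are bounded. For an arm of determinant $a$ at $v$, choose a node $w$ with $G_{vw}\neq0$. By \eqref{arm}, $G_{vw}/a$ is a non-zero element of $\frac1D\Z$, so $a\leq4D\sqrt F$.

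Thus there are finitely many possibilities for the chains and for the way they are attached. Given these, the diagonal entries of \eqref{schur} recover the weights of the nodes from $B'$.

\emph{Step 2. A normal tree with $D=1$ has $\Phi>4$.}

Such a tree has a node, because chains have determinant at least two. Choose a node $v$ which meets at most one bridge, so that $v$ has at least two arms.

An arm of determinant two is a single vertex of weight $-2$. Two such arms at $v$ would give two rows of $B$ which agree modulo $2$, and $D$ would be even. So some arm at $v$ has determinant $a\geq3$. Choose a node $w$ with $G_{vw}\neq0$. The matrix $G$ is integral, so \eqref{arm} gives $|G_{vw}|\geq3$.

If $w=v$, then $\Phi\geq9n_v>4$. If $w\neq v$, then every node meets a bridge and so has at most $d-1$ arms, where $d$ is its valence. This gives $m_v,m_w\geq\frac12$, and $\Phi\geq2\cdot\frac14\cdot9>4$.

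\emph{Step 3. Connected sums.}

Let $M=M(T_1)\#\cdots\#M(T_r)$ with each $T_i$ normal, so that $\lambda(M)=\sum_i\lambda(M(T_i))$. Lemmas \ref{plumbing} and \ref{positive} show that every term exceeds $-2$. By Step 2, the term of a summand with trivial homology exceeds $2$. This proves the last assertion of the theorem.

Now assume that $|H_1(M)|\leq C$ and $\lambda(M)\leq C$. At most $\log_3C$ summands have non-trivial homology. So every term is at most $C+2\log_3C$, and at most $C/2+\log_3C$ summands have trivial homology. Hence $r$ is bounded, and Step 1 leaves finitely many choices for each $T_i$. \qed

\subsection{Proof of Theorem \ref{main}}

Let $K'\in\cG$ satisfy the condition in (1) or in (2). Theorem \ref{cover}, with $p=2$, gives
\[
|H_1(\Sigma^2_{K'})|=|H_1(\Sigma^2_K)|,\qquad\lambda(\Sigma^2_{K'})=\lambda(\Sigma^2_K).
\]
By Theorem \ref{proper}, there are finitely many possibilities for $\Sigma^2_{K'}$. By Theorem \ref{finitecover}, each is the double branched cover of finitely many knots.

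If $K$ is the unknot, then $\Sigma^2_{K'}$ has trivial homology and $\lambda=0$. So it is $S^3$, by Theorem \ref{proper}, and $K'$ is the unknot by \cite{Wal}. \qed

\begin{remark}
Two loops are not enough. For $n\geq1$ let $J_n$ be the pretzel knot $P(-2n-1,4n+1,4n+3)$, which has trivial Alexander polynomial. Let $K_n$ be the connected sum of $J_n$ with its mirror image. The two-loop part is additive under connected sum and changes sign under reflection. So the knots $K_n\in\cG$ all have the same one-loop and two-loop parts as the unknot. On the other hand, $\Sigma^2_{J_n}=\pm\Sigma(2n+1,4n+1,4n+3)$. By Example \ref{brieskorn}, the numbers $\lambda(\Sigma^2_{K_n})=2\lambda(\Sigma^2_{J_n})$ tend to infinity.
\end{remark}

\appendix
\section{The rational lift, the surgery formula and graph manifolds}

\subsection{Diagrams}\label{diagrams}

Diagrams are uni-trivalent graphs modulo the AS and IHX relations, with rational coefficients, graded by half the number of vertices. Products, exponentials and logarithms refer to disjoint union. We regard the Kontsevich integral $Z(K)$ of a zero-framed knot as a series of such diagrams, by the PBW isomorphism \cite{BN1}. Its logarithm consists of connected diagrams.

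Let $\omega_{2n}$ be the wheel with $2n$ legs, and $\theta$ the theta graph. The value of $Z$ on the unknot is \cite{BLT}
\[
\Omega=\exp\Big(\frac1{48}\,\omega_2-\frac1{5760}\,\omega_4+\cdots\Big).
\]
The bracket $\langle X,Y\rangle$ is the sum of all ways of gluing all legs of $X$ to all legs of $Y$, respecting colours.

We write $\hat Z(M)$ for the LMO invariant of a rational homology sphere in the normalisation given by the \AA rhus integral, as in \cite{BL,GK2}. It is multiplicative under connected sum, and $\log\hat Z(M)=\sum_{d\geq1}z_d(M)$.

\subsection{The rational lift and branched covers}\label{rational}

A bead is a rational function of $t$ placed on an oriented edge. The map $\Hair$ substitutes $e^x$ for $t$ and interprets $x^n$ as $n$ legs attached to that edge.

\begin{theorem}[\cite{K2,GK1}]\label{GKrat}
The rational lift $Z^{\rm rat}(K)$ is represented by a pair $\big(W,\exp\sum_{d\geq1}s_d\big)$. Here $W$ is a Hermitian matrix over $\Z[t^{\pm1}]$ with $\det W=\pm\Delta_K$. Each $s_d$ is a finite combination of connected trivalent graphs with $2d$ vertices and beads in $\Q[t^{\pm1},\Delta_K^{-1}]$. Moreover
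\[
Z^{(d+1)}(K)=\Hair(s_d)\qquad(d\geq1),
\]
and $Z^{(1)}(K)-\log\Omega$ is the series of wheels obtained from $-\frac12\log\Delta_K(e^x)$ by replacing $x^{2n}$ with $\omega_{2n}$.
\end{theorem}

Let $\alpha_p$ be the power $\nu^{-(p-1)/p}$ of the Kontsevich integral $\nu$ of the unknot, as in \cite{GK2}. It is the exponential of a series of connected diagrams, each with at least two legs and at least one loop.

The \emph{twisting} of $Z^{\rm rat}(K)$ by $\alpha_p$ replaces $t$ by $te^h$, where $h$ marks a leg, and then glues all $h$-legs to $\alpha_p$. Its diagram part is
\begin{multline}\label{twist}
\exp\sum_{d\geq1}\tilde s_d=\Big\langle\alpha_p(h),\
\exp\Big(-\frac12\tr\log\big(W(te^h)W(t)^{-1}\big)\Big)\\
\cdot\exp\sum_{d\geq1}s_d\big|_{t\mapsto te^h}\Big\rangle .
\end{multline}
Here $\tilde s_d$ is connected and has $2d$ vertices. The trace closes a product of beads and legs into a loop.

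Let $\Gamma$ be a connected graph whose beads are powers of $t$, with exponents defining $\beta\in H^1(\Gamma;\Z)$. Then $\Lift_p\Gamma$ is $p$ times the underlying graph if $\beta\equiv0\pmod p$, and is zero otherwise. Beads with no poles at $p$-th roots of unity are first reduced modulo $t^p-1$. The map is extended linearly and multiplicatively.

\begin{theorem}[{\cite[Theorem 1]{GK2}}]\label{GKcover}
If $\Sigma^p_K$ is a rational homology sphere, then
\[
\hat Z(\Sigma^p_K)=e^{\sigma_p(K)\theta/16}\,\Lift_p\Big(\exp\sum_{d\geq1}\tilde s_d\Big),
\]
where $\sigma_p(K)$ is the sum of the signatures of $K$ at the $p$-th roots of unity.
\end{theorem}

\subsection{The wheeled surgery formula}

For a framed link $L$, let $Z^{\rm wh}(L)$ be the result of applying the inverse of the wheeling isomorphism of \cite{BLT} to every component of its Kontsevich integral. Legs are coloured by components. We write $v\frown w$ for a strut with ends coloured $v$ and $w$, and $\Omega_v$ for $\Omega$ with its legs coloured $v$.

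\begin{theorem}[\cite{BL}]\label{BLthm}
The following hold modulo link relations.
\begin{enumerate}
\item The zero-framed unknot $U_v$ has $Z^{\rm wh}=\langle\Omega,\Omega\rangle^{-1}\Omega_v$.
\item The zero-framed positive Hopf link has $Z^{\rm wh}=\langle\Omega,\Omega\rangle^{-1}\exp(v\frown w)$.
\item A connected sum along a component $v$ satisfies
\[
Z^{\rm wh}(L\#_vL')=Z^{\rm wh}(L)\,Z^{\rm wh}(L')\,Z^{\rm wh}(U_v)^{-1}.
\]
\item Adding $f$ to the framing of $v$ multiplies $Z^{\rm wh}$ by $\exp\big(\frac f2\,v\frown v-\frac f{48}\theta\big)$.
\end{enumerate}
Suppose that the linking matrix $B$ of $L$ is invertible, and write
\[
Z^{\rm wh}(L)\prod_v\Omega_v=P\,\exp\Big(\frac12\sum B_{vw}\,v\frown w\Big),
\]
where $P$ has no struts. Then, for some $c\in\Q$,
\[
\hat Z(S^3_L)=e^{c\theta}\Big\langle\exp\Big(-\frac12\sum(B^{-1})_{vw}\,v\frown w\Big),\ P\Big\rangle .
\]
\end{theorem}

\subsection{Graph manifolds and their involutions}

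\begin{theorem}[\cite{Neu}]\label{normal}
A closed oriented graph manifold of odd order is a connected sum of manifolds $M(T)$, where each $T$ is a normal tree. The empty sum is $S^3$.
\end{theorem}

This is the special case of Neumann's normal form in which $H^1(M;\Z/2)=0$. That condition excludes cycles in the plumbing graph, and base surfaces other than spheres.

\begin{theorem}\label{finitecover}
A closed graph manifold $M$ is the double branched cover of only finitely many knots in $S^3$.
\end{theorem}

This is a standard consequence of the following results. The double branched cover of a prime knot is prime \cite{KT} and is not $S^3$ \cite{Wal}. By uniqueness of prime decompositions, we may therefore assume that $M$ is irreducible.

If $M$ is not Seifert fibred, then it is Haken. A closed orientable Haken manifold which is not Seifert fibred admits only finitely many finite group actions up to conjugacy \cite{Zim}. The conjugacy class of the covering involution determines the knot up to orientations.

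If $M$ is a lens space, the knot is the corresponding two-bridge knot \cite{HR}. If $M$ is any other Seifert manifold, the orbifold theorem shows that the knot is a torus knot or a Montesinos knot \cite{BP,Dun}. Its parameters are then determined by the Seifert invariants of $M$, up to finitely many choices \cite{Mon}.

\end{document}
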